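\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\Nev}{\mathcal N}
\newcommand{\sF}{\bm F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\re}{Re}

\title{Zero Sets for the Nevanlinna Class of the Polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every polydisk of dimension at least two, there is a Gaussian
analytic function whose zero set a.s.\ satisfies the Blaschke condition and yet
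is a set of uniqueness for the Nevanlinna class. Thus the theorem of Henkin
(1975) and Skoda (1976) fails for the polydisk, even if extra zeros are allowed,
and a meromorphic function of bounded characteristic need not be a quotient of
Nevanlinna functions. A second Gaussian analytic function a.s.\ belongs to the
Nevanlinna class while its zero set is a set of uniqueness for the Smirnov class.
\end{abstract}

\maketitle

\section{Introduction}

Zero sets of analytic functions of restricted growth in polydisks were studied
systematically by Rudin \cite{Rudin}. For strictly pseudoconvex domains, Henkin
\cite{Henkin} and Skoda \cite{Skoda} later proved that the Blaschke condition
characterizes the zero sets of the Nevanlinna class, as it does in the disk.
Our subject is whether the same is true in the polydisk. We answer this with
Gaussian analytic functions, used in the manner of Lyons and Zhai \cite{LZ},
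that is, as a source of zero sets that no function of a given class can have.
Earlier work is discussed in Section~\ref{s.hist}; for general background, see
\cite{Rudin} on polydisks and \cite{HKPV} on Gaussian analytic functions.

Let $\D$ be the unit disk and $\T$ the unit circle. On every torus, $m$ denotes
normalized Haar measure. For a function $u$ on $\D^d$, write
\[
M(u,r):=\int_{\T^d}u(r\zeta)\,dm(\zeta)\,.
\]
If $u\not\equiv-\infty$ is plurisubharmonic, then $M(u,r)$ is finite for $r>0$
and increases with $r$. For $f$ analytic in $\D^d$, put
\[
\sing(f):=\lim_{y\to\infty}\,\sup_{r<1}M\bigl((\log|f|-y)^+,r\bigr)\in[0,\infty]\,.
\]
The \dfn{Nevanlinna class} $\Nev(\D^d)$ consists of the $f$ with
$\sup_r M(\log^+|f|,r)<\infty$, or equivalently $\sing(f)<\infty$. The
\dfn{Smirnov class} $\Nev_*(\D^d)$ consists of those for which the functions
$\zeta\mapsto\log^+|f(r\zeta)|$ are uniformly integrable, or equivalently
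$\sing(f)=0$.

The zero set $Z(f)$ of $f\not\equiv0$, taken with multiplicities, satisfies the
\dfn{Blaschke condition} if
\begin{equation}\label{e.blaschke}
\sup_{r<1}M(\log|f|,r)<\infty\,.
\end{equation}
This condition depends only on the zeros, and it is necessary for
$f\in\Nev(\D^d)$. When $f(0)\ne0$, Jensen's formula on the lines through the
origin turns it into
\[
\int_{\T^d}\ \sum_{\lambda\in\D:\ f(\lambda\zeta)=0}(1-|\lambda|)\,dm(\zeta)<\infty\,.
\]
A \dfn{set of uniqueness} for a class is a set on which no member of the class
vanishes, other than $0$.

By a \dfn{Gaussian analytic function} on $\D^d$ we mean a series
$\sF=\sum_\nu\xi_\nu e_\nu$, where the $\xi_\nu$ are independent standard
complex Gaussian random variables, the $e_\nu$ are analytic, and
$\sum_\nu|e_\nu|^2$ converges locally uniformly and vanishes nowhere. Such a
series a.s.\ converges locally uniformly, as in \cite[Lemma 2.2.3]{HKPV}. Its
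\dfn{potential} is $u:=\frac12\log\sum_\nu|e_\nu|^2$. For each $z$, the variable
$\sF(z)e^{-u(z)}$ is standard complex Gaussian.

Here is the principal theorem.

\begin{thm}\label{t.main}
Let $d\ge2$. There is a Gaussian analytic function $\sF$ on $\D^d$ such that
a.s.\ $Z(\sF)$ is a smooth hypersurface that satisfies the Blaschke condition
and is a set of uniqueness for $\Nev(\D^d)$.
\end{thm}

The same construction separates the Nevanlinna class from the Smirnov class.

\begin{thm}\label{t.main2}
Let $d\ge2$. There is a Gaussian analytic function $\sF$ on $\D^d$ such that
a.s.\ $\sF\in\Nev(\D^d)$ and $Z(\sF)$ is a set of uniqueness for $\Nev_*(\D^d)$.
\end{thm}

A meromorphic function $f/g$, where $f$ and $g$ are analytic and their common
zeros have codimension at least $2$, has \dfn{bounded characteristic} if
$\sup_r M\bigl(\log(|f|^2+|g|^2),r\bigr)<\infty$. In the disk, Nevanlinna's
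theorem makes every such function a quotient of bounded analytic functions. In
the polydisk, even the following much weaker representations can fail.

\begin{cor}\label{c.main}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] Some meromorphic function of bounded characteristic on $\D^d$ is not
a quotient of two functions in $\Nev(\D^d)$.
\item[(ii)] Some function in $\Nev(\D^d)$ is not a quotient of two functions in
$\Nev_*(\D^d)$.
\end{enumerate}
\end{cor}

Both theorems come from one lower bound for $\sing(f)$. Call a continuous
function $\rho\ge0$ on $\T^2$ a \dfn{Jensen density} if
\begin{equation}\label{e.jensen}
\int_{\T^2}u\rho\,dm\ge M(u,1/e)
\end{equation}
for every $u\not\equiv-\infty$ that is plurisubharmonic near $\overline\D{}^2$.
Taking $u=\pm1$ shows that $\int\rho\,dm=1$.

\begin{thm}\label{t.quant}
Let $\sF$ be a Gaussian analytic function on $\D^2$ with potential $u$. For
$j\ge1$, let $r_j\in[1/2,1)$ and $H_j\ge2^j$, and let $\rho_j\le H_j$ be a Jensen
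density. Put
\[
\Lambda:=\limsup_{j\to\infty}\frac1{H_j}\int_{\T^2}u(r_j\zeta)\rho_j(\zeta)\,dm(\zeta)\,.
\]
Then a.s.\ $d\sF\ne0$ on $Z(\sF)$, and every analytic $f\not\equiv0$ that vanishes
on $Z(\sF)$ satisfies $\sing(f)\ge\Lambda$.
\end{thm}

\begin{thm}\label{t.exist}
In Theorem~\ref{t.quant}, one can choose $\sF$, $r_j$, $H_j$ and $\rho_j$ so as to
have either of the following:
\begin{enumerate}
\item[(a)] $\sup_r M(u,r)\le1$ and $\Lambda=\infty$;
\item[(b)] $\sup_r M(u^+,r)\le3$ and $\Lambda\ge1/200$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorems~\ref{t.main} and \ref{t.main2} from Theorems~\ref{t.quant} and \ref{t.exist}]
First let $d=2$, and let $\xi$ be standard complex Gaussian. Tonelli's theorem gives
\begin{gather*}
\E\,M(\log|\sF|,r)=M(u,r)+\E\log|\xi|\,,\\
\E\,M(\log^+|\sF|,r)\le M(u^+,r)+\E\log^+|\xi|\,.
\end{gather*}
Both random means increase with $r$. By monotone convergence, $\sF$ a.s.\
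satisfies \eqref{e.blaschke} in case (a) and a.s.\ belongs to $\Nev(\D^2)$ in case
(b). Theorem~\ref{t.quant} supplies the remaining assertions.

For $d>2$, regard $\sF$ as a function on $\D^2\times\D^{d-2}$. Let $f$ be analytic
on $\D^d$ and fix $z'\in\D^{d-2}$. Since $(\log|f|-y)^+$ is plurisubharmonic, the
Poisson inequality in the last $d-2$ variables gives
$\sing\bigl(f(\cdot,z')\bigr)\le C(z')\sing(f)$. So if $f$ vanishes on $Z(\sF)$
and lies in the class in question, then each slice $f(\cdot,z')$ is $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
Let $\sF$ and $\sF'$ be independent copies of the function from case (a). The
expectation of $M\bigl(\log(|\sF|^2+|\sF'|^2),r\bigr)$ is $2M(u,r)$ plus a
constant, so these means are a.s.\ bounded. Given $\sF$, the function $\sF'$ is
a.s.\ non-zero at every point of a countable dense subset of $Z(\sF)$. Hence
$\sF/\sF'$ has bounded characteristic, and in any representation
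$\sF/\sF'=f/g$, the numerator $f$ vanishes on $Z(\sF)$. This proves (i). For (ii),
take the function of Theorem~\ref{t.main2} and argue in the same way about the
numerator.
\end{proof}

\subsection{History of Zero Sets in Polydisks}\label{s.hist}

In the disk, the classes $H^\infty\subset H^p\subset\Nev_*\subset\Nev$ all have the
same zero sets, namely the Blaschke sequences. For $d\ge2$, the lower part of this
scale has long been known to split. Rudin \cite[Chapter 4]{Rudin} gave an $H^p$
function whose zero set is a set of uniqueness for $H^\infty$, and Miles
\cite{Miles} showed that different exponents $p$ give different zero sets. Chee
\cite{Chee} showed that a generalized Blaschke condition is not sufficient for
bounded functions.

These examples leave room for a positive theorem at the top of the scale. The
ball shows as much: there, too, the zero sets of $H^p$ depend on $p$, and yet the
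theorem of Henkin and Skoda holds. For the polydisk, Zarantonello \cite{Zar} gave
a sufficient condition for $\Nev(\D^d)$ in terms of the position of the zeros near
$\T^d$. Charpentier \cite{Char} characterized, by conditions of Blaschke type, the
zero sets of larger classes on the bidisk, defined by weighted volume integrals of
$\log^+|f|$. He also gave sufficient conditions for $\Nev(\D^2)$ itself. See
Andersson \cite{And} for weighted classes in polydisks.

We know of no earlier result deciding whether \eqref{e.blaschke} suffices for
$\Nev(\D^d)$, or whether $\Nev(\D^d)$ and $\Nev_*(\D^d)$ have the same zero sets.
Theorems~\ref{t.main} and \ref{t.main2} answer both questions in the negative, and
in the strong form that permits additional zeros. We do not obtain a
characterization of the zero sets of either class.

Testing uniqueness against Jensen measures is an established method; see
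Khabibullin \cite{Khab} and, for a recent instance, Hou and Yang \cite{HY}. Our
Jensen densities are produced by adaptive rules modeled on Hardy martingales
\cite{Garling} and on the tactics of Krengel and Sucheston \cite{KS}. They are
carried to $\T^2$ by a lacunary substitution, as in Bourgain \cite{Bourgain}.
Redistributing mass on the torus by adding a pluriharmonic function of high
frequency is a device of Rudin \cite[Chapter 2]{Rudin}.

\subsection{Lyons and Zhai's Approach}

Shapiro \cite{Shapiro} proposed Gaussian power series as a way to tell apart the
zero sets of Bergman spaces, and Lyons and Zhai \cite{LZ} proved his conjectures.
Their argument has two steps. If $f$ is divisible by $\sF$, then Jensen's formula
bounds the circular means of $\log|f|$ from below by those of $\log|\sF|$. The
arithmetic--geometric mean inequality and the negative moment
$\E|\xi|^{-1}=\sqrt\pi$ then allow $\log|\sF|$ to be replaced by the potential.
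Theorem~\ref{t.quant} is this argument with Jensen densities in place of circles.

Haar measure on tori would be useless here, because \eqref{e.blaschke} says that
its means stay bounded. The bidisk offers more, however. For positive integers $J$
and $J'$, a probability density that is a function of
$\zeta_1^J\bar\zeta_2^{J'}$ is an average of boundary measures of the analytic
disks $\lambda\mapsto(\lambda^{J'}\zeta_1,\lambda^J\zeta_2)$. By composing such
densities, we shall obtain the following deterministic statement.

\begin{pro}\label{p.block}
Let $S\ge0$ be continuous on $\T^2$ with mean $\sigma>0$, and let $0<\epsilon<1$.
There are an entire map $G$ from $\C^2$ to a finite-dimensional Hilbert space,
without zeros in $\overline\D{}^2$, a number $H\ge1/\epsilon$, and a Jensen density
$\rho\le H$ such that, with $v:=\log\|G\|$,
\begin{enumerate}
\item[(i)] $\|G(0)\|=1$, and $\|G(z)-G(0)\|\le\epsilon$ for $z\in(1-\epsilon)\D^2$;
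\item[(ii)] $\int_{\T^2}v\,dm\le\epsilon$;
\item[(iii)] $\int_{\T^2}(S+v)^-\,dm\le\epsilon$;
\item[(iv)] $\int_{\T^2}v\rho\,dm\ge\sigma H/100$.
\end{enumerate}
\end{pro}

\begin{proof}[Proof of Theorem~\ref{t.exist} from Proposition~\ref{p.block}]
For $j\ge1$, apply the proposition with $\epsilon=2^{-j}$ and a function $S_j$ of
mean $\sigma_j$, specified below. Call the results $G_j$, $v_j$, $H_j$, $\rho_j$. By
(i), the product $\prod_j\langle G_j(z),G_j(z')\rangle$ converges locally uniformly
on $\D^2\times\D^2$. It is a positive definite kernel by Schur's product theorem.
An orthonormal basis $(e_\nu)$ of its reproducing kernel Hilbert space gives a
Gaussian analytic function with potential $u=\sum_j v_j$.

By (iv) and continuity, there is $r_j\in[1/2,1)$ with
$\int v_j(r_j\zeta)\rho_j(\zeta)\,dm\ge\sigma_jH_j/200$. The function $u-v_j$ is
plurisubharmonic and vanishes at $0$, so \eqref{e.jensen} gives
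$\int(u-v_j)(r_j\zeta)\rho_j(\zeta)\,dm\ge0$. Therefore
\[
\Lambda\ge\limsup_{j\to\infty}\sigma_j/200\,.
\]
Also, $M(u,r)\le\sum_j2^{-j}=1$ by (ii). The choice $S_j\equiv j$ now gives (a).

For (b), take $S_1\equiv1$ and $S_{j+1}:=(S_j+v_j)^+$. Since $\int v_j\,dm\ge v_j(0)=0$,
(ii) and (iii) give $\sigma_j\le\sigma_{j+1}\le\sigma_j+2^{1-j}$. Thus
$1\le\sigma_j\le3$. On $\T^2$ we have $v_1+\dots+v_j\le S_{j+1}$, whence
\[
M\bigl((v_1+\dots+v_j)^+,r\bigr)\le\sigma_{j+1}\le3\qquad(r\le1)\,.
\]
It remains to let $j\to\infty$ with $r<1$ fixed.
\end{proof}

\section{Proofs}

We begin with Theorem~\ref{t.quant}. We then construct a density and a
plurisubharmonic function on a polydisk of high dimension, and finally carry both
to the bidisk to obtain Proposition~\ref{p.block}.

\begin{proof}[Proof of Theorem~\ref{t.quant}]
Fix $\nu$ and condition on all the Gaussian coefficients except $\xi_\nu$. On the
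set $\{e_\nu\ne0\}$, the function $\sF/e_\nu$ is $\xi_\nu$ plus a known analytic
function. By Sard's theorem, $0$ is a.s.\ not a critical value of it. These
countably many sets cover $\D^2$, so a.s.\ $d\sF\ne0$ on $Z(\sF)$.

The arithmetic--geometric mean inequality and Tonelli's theorem give
\[
\E\exp\Bigl(-\int\log\bigl|(\sF e^{-u})(r_j\zeta)\bigr|\,\rho_j\,dm\Bigr)
\le\int\E\bigl|(\sF e^{-u})(r_j\zeta)\bigr|^{-1}\rho_j\,dm=\sqrt\pi\,.
\]
By Markov's inequality and the Borel--Cantelli lemma, a.s.\ for all large $j$,
\begin{equation}\label{e.lower}
\int\log|\sF(r_j\zeta)|\,\rho_j\,dm\ge\int u(r_j\zeta)\,\rho_j\,dm-j\,.
\end{equation}
Fix a sample with both properties, and let $f\not\equiv0$ vanish on $Z(\sF)$. Then
$f=\sF g$ with $g\not\equiv0$ analytic. Apply \eqref{e.jensen} to $\log|g(r_jz)|$ and
add \eqref{e.lower}. For $y\ge0$ and large $j$, we obtain
\begin{align*}
y+H_j\sup_{r<1}M\bigl((\log|f|-y)^+,r\bigr)
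&\ge\int\log|f(r_j\zeta)|\,\rho_j\,dm\\
&\ge\int u(r_j\zeta)\,\rho_j\,dm-j+M\bigl(\log|g|,1/(2e)\bigr)\,.
\end{align*}
Divide by $H_j$, let $j\to\infty$, and then let $y\to\infty$.
\end{proof}

Consider the torus $\T^D\times\T^D$, with coordinates $a_1,\dots,a_D$ and
$b_1,\dots,b_D$. A \dfn{state} is a triple $(\psi,i,j)$, where $0\le i,j\le D$ and
$\psi\ge0$ is a bounded measurable function of $a_1,\dots,a_i,b_1,\dots,b_j$ only.
We call these variables \emph{revealed}. Three moves are allowed on a state:
\begin{itemize}
\item \emph{split} it into two states $(\psi',i,j)$ and $(\psi'',i,j)$ with
$\psi'+\psi''=\psi$;
\item \emph{advance} it to $(\psi,i',j')$, where $i'\ge i$ and $j'\ge j$;
\item \emph{couple}, that is, replace it by a state $(\psi',i+1,j+1)$, where $\psi'$
depends on $a_{i+1}$ and $b_{j+1}$ only through $a_{i+1}\bar b_{j+1}$, and the
average of $\psi'$ over these two variables is $\psi$.
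\end{itemize}
Start from the single state $(1,0,0)$, make finitely many moves, and add up the
functions of the resulting states. We call the sum a \dfn{strategy density}; its
integral is $1$. It is a \dfn{polynomial strategy density} if all the functions
that occur along the way are trigonometric polynomials. The rules are preserved
when every function is convolved with the same product Fej\'er kernel. Hence the
Fej\'er means of a strategy density are polynomial strategy densities.
Theorem~\ref{t.transfer} in the appendix turns these into Jensen densities on
$\T^2$.

Fix $n\ge3$ and put
\[
D:=n^2,\qquad\delta:=\frac1{4n},\qquad K:=\delta^{-n},\qquad
I:=\{e^{i\theta}:|\theta|\le\pi\delta\}\,.
\]
Thus $m(I)=\delta$, and the set $I\cdot I$ of products has measure $2\delta$. For
$1\le k,s\le n$, define
\[
i(k,s):=(k-1)n+s,\qquad j(k,s):=(n-k)n+s,\qquad
\chi_{k,s}:=a_{i(k,s)}\,\bar b_{j(k,s)}\,.
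\]
The variables are thereby grouped into $n$ blocks, indexed by $k$, which the $a$'s
and the $b$'s traverse in opposite orders. Let
\[
E_k:=\{\chi_{k,s}\in I\text{ for all }s\}\,,\qquad\text{so that}\quad m(E_k)=1/K\,.
\]
The average of the densities $K\one_{E_k}$ equals $K$ where all the $E_k$ meet. The
first lemma gains a factor of order $n$ over this.

\begin{lem}\label{l.density}
There is a strategy density $w_0\le4K/n$ that vanishes outside $\bigcup_kE_k$.
\end{lem}

\begin{proof}
Split the initial state into $n$ states $(1/n,0,0)$, and treat the $k$th of them as
follows. Advance to $\bigl(i(k,1)-1,\,j(k,1)-1\bigr)$. Then couple $n$ times,
multiplying by $\delta^{-1}\one_I(\chi_{k,s})$ for $s=1,\dots,n$. The function is now
$(K/n)\one_{E_k}$. The $a$'s of the blocks up to $k$ are revealed, as are the $b$'s
of the blocks from $k$ on.

Set $l:=k+1$ and $l':=k-1$. For $s=1,2,\dots$, as long as $l\le n$ and $l'\ge1$,
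carry out the following round. Advance to $\bigl(i(l,s)-1,\,j(l',s)-1\bigr)$ and
multiply by
\begin{equation}\label{e.factor}
(1-2\delta)^{-1}\,\one\{\chi_{l,s}\,\chi_{l',s}\notin I\cdot I\}\,.
\end{equation}
This is a coupling move, because $\chi_{l,s}\chi_{l',s}$ equals
$a_{i(l,s)}\bar b_{j(l',s)}$ times a product of variables that are already revealed.
Next, split according to whether $\chi_{l,s}\in I$, and continue separately on the
two branches.
\begin{itemize}
\item On the branch where $\chi_{l,s}\notin I$, the function vanishes on $E_l$.
Increase $l$ by $1$.
\item On the other branch, \eqref{e.factor} forces $\chi_{l',s}\notin I$, so the
function vanishes on $E_{l'}$. Decrease $l'$ by $1$.
\end{itemize}
Each round disposes of one block, so there are fewer than $n$ rounds. Neither
coordinate of the position ever decreases, so all the moves are legitimate.

For fixed $k$, the final functions are supported on disjoint subsets of $E_k$. Their
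sum is thus at most $(K/n)(1-2\delta)^{-n}\le2K/n$. Each of them vanishes either on
all $E_l$ with $l>k$ or on all $E_l$ with $l<k$. At a given point, therefore, only
the least and the greatest $k$ whose $E_k$ contains the point can contribute.
\end{proof}

Let $w$ and $W_k$ be the Fej\'er means of $w_0$ and $K\one_{E_k}$, and put
$W:=\sum_kW_k$. Since $\int\sum_kK\one_{E_k}\,w_0\,dm\ge K$, we may fix the order of
these means so large that
\begin{equation}\label{e.Ww}
\int Ww\,dm\ge K/2\,.
\end{equation}
Note that $w$ is a polynomial strategy density with $w\le4K/n$, and that $W_k\ge0$
has mean $1$.

For an integer $N$, introduce new coordinates $(\alpha,\beta)$ on $\T^D\times\T^D$ by
\begin{equation}\label{e.change}
a_i=\prod_{h\le i}\alpha_h^{N^{i-h}},\qquad b_j=\prod_{h\le j}\beta_h^{N^{j-h}}\,.
\end{equation}
This is an automorphism of the torus, so it preserves $m$. We view the torus as the
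distinguished boundary of the polydisk $\D^{2D}$ in the variables $(\alpha,\beta)$.
The function $W-n$ has mean $0$ and is at least $-n$. The second lemma extends it to
a plurisubharmonic function whose value at the origin is bounded independently of
$n$.

\begin{lem}\label{l.psh}
If $N$ is large enough, then there is a continuous function $V$ on
$\overline\D{}^{2D}$, plurisubharmonic in $\D^{2D}$, such that $V=W-n$ on $\T^{2D}$
and $-4\le V(0)\le0$.
\end{lem}

\begin{proof}
For $c\in\C$, the function
\[
\phi_c(A,B):=\re(cA\bar B)-|c|\sqrt{(1-|A|^2)(1-|B|^2)}
\]
is plurisubharmonic in $\D^2$. To check this, take $|c|=1$ and write
$x:=\sqrt{1-|A|^2}$ and $y:=\sqrt{1-|B|^2}$. The diagonal entries of the Levi matrix
are $y(1+x^2)/(4x^3)$ and $x(1+y^2)/(4y^3)$. The off-diagonal entry is
$c/2-\bar AB/(4xy)$. The determinant is non-negative because, by the Cauchy--Schwarz
inequality,
\[
(2xy+|A||B|)^2\le(2x^2+|A|^2)(2y^2+|B|^2)=(1+x^2)(1+y^2)\,.
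\]

We may write
\[
W_k=1+\sum_{\gamma\in\mathcal E}\re\Bigl(c_\gamma\prod_s\chi_{k,s}^{\gamma_s}\Bigr)\,,
\]
where $\mathcal E$ is a finite non-empty set of vectors in $\Z^n$ whose last non-zero
entry is positive. Let $C_0$ bound the moduli of their entries, and let
$C:=\sum_\gamma|c_\gamma|$. Put
\[
A_{k,\gamma}:=\prod_sa_{i(k,s)}^{\gamma_s},\qquad
B_{k,\gamma}:=\prod_sb_{j(k,s)}^{\gamma_s}\,.
\]
Suppose that $N\ge2C_0+1$, and let $a_i$ be the last variable that occurs in
$A_{k,\gamma}$. By \eqref{e.change}, the exponent of $\alpha_h$ in $A_{k,\gamma}$ lies
between $N^{i-h}/2$ and $2C_0N^{i-h}$ for $h\le i$, and is $0$ for $h>i$. The same
holds for $B_{k,\gamma}$ and $\beta$. Thus $A_{k,\gamma}$ and $B_{k,\gamma}$ are
non-constant analytic monomials. With $R:=N/(4C_0)$, they satisfy
\begin{equation}\label{e.order}
|A_{l,\gamma}|\le|A_{k,\gamma'}|^R\quad\text{and}\quad
|B_{k,\gamma}|\le|B_{l,\gamma'}|^R
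\qquad(k<l,\ \gamma,\gamma'\in\mathcal E)
\end{equation}
on $\overline\D{}^{2D}$. Choose $\eta\in(0,1)$ with $2Cn\eta<1$, and then $N$ so large
that $R>1$ and $\eta^{2/R}\ge1-\eta^2$. Define
\[
V_k:=\Bigl(1+\sum_{\gamma\in\mathcal E}\phi_{c_\gamma}(A_{k,\gamma},B_{k,\gamma})\Bigr)^+,
\qquad\Sigma:=\sum_k(V_k-1)\,.
\]
These functions are continuous and plurisubharmonic, and $\Sigma=W-n$ on the torus.

Let $O_k$ be the relatively open subset of $\overline\D{}^{2D}$ on which
$|A_{k,\gamma}|<\eta$ and $|B_{k,\gamma}|<\eta$ for all $\gamma$. The union
$O:=\bigcup_kO_k$ contains the origin and misses the torus. We claim that $\Sigma>-4$
on the relative boundary of $O$.

At a point of that boundary, there is a $k$ with $|A_{k,\gamma}|\le\eta$ and
$|B_{k,\gamma}|\le\eta$ for all $\gamma$. By \eqref{e.order}, $|A_{l,\gamma}|<\eta$ for
all $l>k$ and all $\gamma$. Suppose that $l\ge k+2$. The point is not in $O_{k+1}$, so
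$|B_{k+1,\gamma'}|\ge\eta$ for some $\gamma'$. By \eqref{e.order} again,
$|B_{l,\gamma}|^2\ge1-\eta^2$ for all $\gamma$. Consequently, $V_l\ge1-2C\eta$. The
symmetric argument gives the same bound for $l\le k-2$. For the remaining indices, of
which there are at most three, we use $V_l\ge0$. Altogether,
$\Sigma\ge-3-2Cn\eta>-4$, as claimed.

Now set $V:=\max\{\Sigma,-4\}$ on $O$ and $V:=\Sigma$ elsewhere. By the claim, $V=\Sigma$
near the boundary of $O$, so $V$ is continuous and plurisubharmonic. Finally,
$-4\le V(0)\le\int_{\T^{2D}}V\,dm=0$.
\end{proof}

To pass from $V$ to analytic functions, we use the following theorem of Demailly
\cite[Proposition 3.1]{Dem}. Let $V$ be plurisubharmonic on a bounded pseudoconvex
domain $\Omega\subset\C^\nu$. For a positive integer $T$, let $(g_i)$ be an orthonormal
basis of the space of analytic functions in $L^2(\Omega,e^{-2TV})$. Then there are
constants $C_1$ and $C_2$, independent of $T$, such that
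\[
V(z)-\frac{C_1}T\le\frac1{2T}\log\sum_i|g_i(z)|^2
\le\sup_{|z'-z|<r}V(z')+\frac1T\log\frac{C_2}{r^\nu}
\]
whenever $r<\operatorname{dist}(z,\partial\Omega)$. If $V$ is continuous, the middle
term therefore converges to $V$ locally uniformly.

\begin{proof}[Proof of Proposition~\ref{p.block}]
Choose $n\ge3$ so that $H:=4K/n\ge1/\epsilon$ and $6\sigma/(n+2)<\epsilon$. Fix $N$ and
$V$ as in Lemma~\ref{l.psh}. Apply Demailly's theorem on $\D^{2D}$, dilate slightly,
truncate the sum, and replace the remaining functions by Taylor polynomials. For every
large $T$, this gives a vector-valued polynomial $g$ with
\[
\bigl|T^{-1}\log\|g\|-V\bigr|\le1\quad\text{on }\overline\D{}^{2D}\,.
\]
Fix such a $T$ with $Q:=T(n+2)\ge\max S$. The function $U:=\log\|g\|-\log\|g(0)\|$ is
continuous on $\overline\D{}^{2D}$, vanishes at $0$, and satisfies
$T(W-n-2)\le U\le T(W-n+6)$ on $\T^{2D}$. With \eqref{e.Ww}, this yields
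\begin{equation}\label{e.U}
\int U\,dm\le6T,\qquad Q+U\ge0\ \text{ on }\T^{2D},\qquad\int Uw\,dm\ge TK/4\,.
\end{equation}
We have no control over the size of $T$. To compensate, we shall let $U$ act only on a
portion $\sigma/Q$ of $\T^2$.

For $0\le x\le1$, define the following integrals over $(\alpha,\beta)\in\T^{2D}$:
\begin{gather*}
\varphi_1(x):=\int U(x\alpha,x\beta)\,dm,\qquad
\varphi_2(x):=\int\bigl(Qx+U(x\alpha,x\beta)\bigr)^-\,dm,\\
\varphi_3(x):=\int U(x\alpha,x\beta)\,(1-x+xw)\,dm\,.
\end{gather*}
They are continuous and vanish at $x=0$. Hence for every $\eta>0$ there is a $C_\eta$
with
\begin{equation}\label{e.phi}
|\varphi_i(x)-x\varphi_i(1)|\le\eta+C_\eta\,x(1-x)\,.
\end{equation}
Moreover, \eqref{e.U} gives
\[
\frac\sigma Q\varphi_1(1)<\epsilon,\qquad\varphi_2(1)=0,\qquad
\frac\sigma Q\varphi_3(1)\ge\frac{\sigma K}{4(n+2)}\ge\frac{\sigma H}{32}\,.
\]

On $\T^2\times\T$, consider the indicator of the set
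$\{(\zeta,\omega):0\le\arg\omega<2\pi S(\zeta)/Q\}$, and let
$\sum_\nu q_\nu(\zeta)\omega^\nu$ be one of its Fej\'er means. Then $\tilde S:=Qq_0$ is
the corresponding Fej\'er mean of $S$. For a large integer $P$, put
\[
q(\zeta):=\sum_\nu q_\nu(\zeta)(\zeta_1\zeta_2)^{\nu P},\qquad
h(z):=2Q\sum_{\nu>0}q_\nu(z)(z_1z_2)^{\nu P}\,,
\]
where $q_\nu(z)$ is read as a Laurent polynomial. Then $0\le q\le1$ and
$\int q\,dm=\sigma/Q$. The function $h$ is a polynomial with $h(0)=0$, and
\begin{equation}\label{e.h}
\re h=Qq-\tilde S\quad\text{on }\T^2\,.
\end{equation}
For large $P$, the integral $\int q(1-q)\,dm$ equals the corresponding integral of the
Fej\'er mean over $\T^2\times\T$. It therefore tends to $0$ as the order of the mean
grows. By \eqref{e.phi}, we can fix that order so that, for all large $P$,
\begin{equation}\label{e.three}
\int\varphi_1(q)\,dm<\epsilon,\qquad
\max|S-\tilde S|+\int\varphi_2(q)\,dm<\epsilon,\qquad
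\int\varphi_3(q)\,dm>\frac{\sigma H}{50}\,.
\end{equation}
Fix such a $P$, large enough that also $|e^h-1|\le\epsilon/2$ on $(1-\epsilon)\D^2$.

Choose $L$ so that $p(z):=(z_1z_2)^Lq(z)$ is a polynomial. By the maximum principle,
$|p|\le1$ on $\overline\D{}^2$. For a positive integer $t$, define
\[
\Phi(z):=\Bigl(\bigl(p(z)z_1^{t^{2i}}\bigr)_{i\le D},\,
\bigl(p(z)z_2^{t^{2j}}\bigr)_{j\le D}\Bigr),\qquad
G:=\frac{e^h\,(g\circ\Phi)}{\|g(0)\|}\,.
\]
Since $\Phi$ maps $\overline\D{}^2$ into $\overline\D{}^{2D}$, the map $G$ has no zeros
there, and $v=\re h+U\circ\Phi$. We have $\Phi(0)=0$, and $\Phi\to0$ uniformly on
$(1-\epsilon)\D^2$ as $t\to\infty$. So (i) holds for large $t$.

On $\T^2$ we have $\Phi=q\cdot(\alpha^*,\beta^*)$, where
\[
\alpha_i^*:=(\zeta_1\zeta_2)^L\zeta_1^{t^{2i}},\qquad
\beta_j^*:=(\zeta_1\zeta_2)^L\zeta_2^{t^{2j}}\,.
\]
Let $w^*$ be the result of substituting $(\alpha^*,\beta^*)$ in $w$, and put
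\[
\rho_0:=1-q+qw^*,\qquad\rho:=(1+\rho_0)/2\,.
\]
Clearly $\rho\le H$. By \eqref{e.change}, the substitution has the form required in
Theorem~\ref{t.transfer}, so $\rho$ is a Jensen density for large $t$.

Every non-trivial character of $\T^2\times\T^{2D}$ remains non-trivial under the
substitution once $t$ is large. Thus the law of $(\zeta,\alpha^*,\beta^*)$ under $m$
converges weakly to Haar measure as $t\to\infty$. Using \eqref{e.h}, $\int\re h\,dm=0$
and $\int w\,dm=1$, we deduce that
\begin{gather*}
\int v\,dm\to\int\varphi_1(q)\,dm,\qquad
\int(\tilde S+v)^-\,dm\to\int\varphi_2(q)\,dm,\\
\int v\rho_0\,dm\to\int\varphi_3(q)\,dm\,.
\end{gather*}
For large $t$, the inequalities \eqref{e.three} now give (ii), (iii), and
$\int v\rho_0\,dm\ge\sigma H/50$. The last of these implies (iv), since
$\int v\,dm\ge v(0)=0$.
\end{proof}

\appendix
\section{A Transference Theorem}

This appendix proves the general result by which strategy densities become Jensen
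densities. Suppose that for each large integer $t$, the coordinates of
$\T^D\times\T^D$ are replaced by characters of $\T^2$ of the form
\[
a_i=\zeta_1^{J_i}\zeta_2^{O(1)},\qquad b_j=\zeta_1^{O(1)}\zeta_2^{J'_j},\qquad
\text{where }J_i\sim t^{2i}\text{ and }J'_j\sim t^{2j}\text{ as }t\to\infty\,.
\]
Write $\psi^*$ for the function on $\T^2$ that results from $\psi$.

\begin{thm}\label{t.transfer}
Let $w$ be a polynomial strategy density, and let $q$ be a trigonometric polynomial on
$\T^2$ with $0\le q\le1$. Put $\rho_0:=1-q+qw^*$. Then $(1+\rho_0)/2$ is a Jensen
density for all large $t$.
\end{thm}

\begin{proof}
By regularization and monotone convergence, it is enough to verify \eqref{e.jensen} for
smooth $u$. Put $B:=M(u,1)-M(u,1/e)\ge0$. We shall show that
\begin{equation}\label{e.goal}
\int u\rho_0\,dm\ge M(u,1/e)-o(1)B\,,
\end{equation}
where $o(1)\to0$ as $t\to\infty$, independently of $u$. Once $o(1)\le1$, averaging
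\eqref{e.goal} with $\int u\,dm=M(u,1/e)+B$ gives the theorem.

For $x=(x_1,x_2)\in[0,\infty)^2$, write
$u_x(\zeta):=u(e^{-x_1}\zeta_1,e^{-x_2}\zeta_2)$, and let $\hat u_x(k)$, $k\in\Z^2$, be
its Fourier coefficients.

\smallskip
\emph{Normalization.} Only coupling moves change the sum of the functions in a
strategy. Each character in such a change $\psi'-\psi$ contains a non-zero power of
$a_{i+1}\bar b_{j+1}$ and no later variable. So for large $t$, all frequencies $k$ of
$\rho_0-1=q(w^*-1)$ satisfy $k_1k_2<0$. It follows that \eqref{e.goal} is unaffected
when we subtract from $u$ a pluriharmonic function that is smooth on
$\overline\D{}^2$. We may therefore assume that $M(u,1/e)=0$ and that $\hat u_0(k)=0$
whenever $k\ne0$ and $k_1k_2\ge0$.

\smallskip
\emph{Bounds on the coefficients.} We claim that for $x\in[0,1]^2$ and $k\in\Z^2$,
\begin{equation}\label{e.coef}
|\hat u_x(k)|\le4B,\qquad\text{and}\qquad
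|\hat u_x(k)|\le\frac{5B}{|k_1|x_1}\quad\text{if }k_1x_1\ne0\,.
\end{equation}
The mean $\hat u_x(0)$ decreases in each coordinate of $x$, so it lies in $[0,B]$. The
Poisson integral of $u_0$ dominates $u_x$, and their difference has mean at most $B$.
Hence
\begin{equation}\label{e.poisson}
\bigl|\hat u_x(k)-e^{-|k_1|x_1-|k_2|x_2}\,\hat u_0(k)\bigr|\le B\,.
\end{equation}
Let $k=(J,-J')$ with $J,J'>0$, and take $x=(J',J)/\max\{J,J'\}$. For $|c|=1$, the
function $1+\re(c\zeta^k)$ is non-negative and is invariant under
$\zeta\mapsto(\lambda^{J'}\zeta_1,\lambda^J\zeta_2)$, $\lambda\in\T$. Subharmonicity in
$\lambda$ gives
\[
\int(u_0-u_x)\bigl(1+\re(c\zeta^k)\bigr)\,dm\ge0\,,
\]
so that $|\hat u_0(k)-\hat u_x(k)|\le B$. Here $Jx_1+J'x_2\ge2$, and thus
\eqref{e.poisson} yields $|\hat u_0(k)|\le2B/(1-e^{-2})\le3B$. The same bound holds for
$-k$, and by the normalization it holds for every other frequency. Another use of
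\eqref{e.poisson} proves the first inequality in \eqref{e.coef}.

For the second, fix $x_2$ and put $\kappa:=|k_1|$. For $y\ge0$, let
$f(y):=\hat u_{(y,x_2)}(k)$ and $\mu(y):=\hat u_{(y,x_2)}(0)$. Both are bounded, and
subharmonicity in $z_1$ gives $|f''-\kappa^2f|\le\mu''$. Solving this differential
equation on the half-line, we obtain
\[
|f(x_1)|\le e^{-\kappa x_1}|f(0)|
+\int_0^\infty\frac{e^{-\kappa|x_1-y|}-e^{-\kappa(x_1+y)}}{2\kappa}\,\mu''(y)\,dy\,.
\]
The kernel is at most $1/(2\kappa)$ everywhere, and at most $ye^{-\kappa x_1/2}$ for
$y\le x_1/2$. In either range it is at most $\min\{y,1\}/(\kappa x_1)$. Since
$|f(0)|\le4B$ and
\[
\int_0^\infty\min\{y,1\}\,\mu''(y)\,dy=\mu(0)-\mu(1)\le B\,,
\]
the claim follows.

\smallskip
\emph{The moves.} Put $x(i,j):=(t^{-2i-1},t^{-2j-1})$. Define the \emph{value} of a
state $(\psi,i,j)$ to be $\int u_{x(i,j)}\,q\psi^*\,dm$. We show that each move lowers
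the total value by at most $o(1)B$. A split leaves it unchanged.

The Fourier coefficients of $q\psi^*$ have $\ell^1$-norm $O(1)$, and its frequencies are
of size $\bigl(O(t^{2i}),O(t^{2j})\bigr)$. Let $0\le x\le x(i,j)$ coordinatewise. Then
$u_{x(i,j)}$ is dominated by the convolution of $u_x$ with a product Poisson kernel,
whose multiplier on these frequencies is $1-O(1/t)$. As $q\psi^*\ge0$, the first bound in
\eqref{e.coef} gives
\begin{equation}\label{e.advance}
\int u_x\,q\psi^*\,dm\ge\int u_{x(i,j)}\,q\psi^*\,dm-o(1)B\,.
\end{equation}
This takes care of advancing.

Consider a coupling move from $(\psi,i,j)$ to $(\psi',i+1,j+1)$. We have
$(a_{i+1}\bar b_{j+1})^*=\zeta_1^J\bar\zeta_2^{J'}$ with $J\sim t^{2i+2}$ and
$J'\sim t^{2j+2}$. Accordingly, $q(\psi')^*$ is a sum of terms with frequencies
\begin{equation}\label{e.freq}
k=\nu(J,-J')+\bigl(O(t^{2i}),O(t^{2j})\bigr),\qquad\nu\in\Z\,,
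\end{equation}
and the terms with $\nu=0$ add up to $q\psi^*$. Put
\[
x^+:=x(i+1,j+1),\qquad s:=\frac{\sqrt t}{JJ'},\qquad x:=x^++(J's,Js)\,.
\]
Then $x\le x(i,j)$ for large $t$. The function
$\lambda\mapsto u(e^{-x_1^+}\zeta_1\lambda^{J'},e^{-x_2^+}\zeta_2\lambda^J)$ is subharmonic
in $\D$. The Poisson inequality at $\lambda=e^{-s}$ shows that $u_x$ is dominated by the
convolution of $u_{x^+}$ with a probability measure whose multiplier is
$e^{-s|J'k_1+Jk_2|}$. On the frequencies \eqref{e.freq}, this multiplier is
$1-O(t^{-3/2})$. Hence
\[
\int u_{x^+}\,q(\psi')^*\,dm\ge\int u_x\,q(\psi')^*\,dm-o(1)B\,.
\]
The frequencies \eqref{e.freq} with $\nu\ne0$ have $|k_1|x_1\ge\sqrt t/2$ for large $t$.
By the second bound in \eqref{e.coef}, we may therefore replace $\psi'$ by $\psi$ on the
right at a cost of $o(1)B$. Now \eqref{e.advance} completes the treatment of coupling.

The number of moves does not depend on $t$. Applying \eqref{e.advance} with $x=0$ to each
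final state and adding, we arrive at
\[
\int u_0\,qw^*\,dm\ge\int u_{x(0,0)}\,q\,dm-o(1)B\,.
\]
The proof of \eqref{e.advance} also gives
$\int u_0(1-q)\,dm\ge\int u_{x(0,0)}(1-q)\,dm-o(1)B$. Since $\hat u_{x(0,0)}(0)\ge0$, the
sum of these two inequalities is \eqref{e.goal}.
\end{proof}

\end{document}
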